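# Semiorthogonal decompositions for stacks without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal X$ be a quasi-smooth derived stack over $\mathbb C$ with a good moduli space and a quadratic norm on graded points. Bu, Pădurariu and Toda decomposed $\mathsf{Coh}(\mathcal X)$ into Hall inductions of window subcategories, assuming that $\mathcal X$ is quasi-symmetric. We remove this assumption, keeping their indexing set and their order. The windows are cut out by a piecewise linear function on the component lattice satisfying a convexity condition, and we prove that such a function always exists. For torus quotients the condition is also necessary. Examples show that quasi-smoothness, the good moduli space and the norm cannot be dropped in turn.

## 1 Introduction

### 1.1 Overview

**1.1.1.** Let $\mathcal X$ be a quasi-smooth derived stack over $\mathbb C$ with a good moduli space. Typical examples are:

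- a quotient $U/G$, where $G$ is reductive, $U$ is quasi-smooth, and a good quotient exists;
- the stack of semistable representations of any quiver, for any stability condition;
- the stack of Gieseker semistable sheaves on a smooth projective surface, for any polarization.

Bu, Pădurariu and Toda [BPT, Theorem 4.1.3] construct a semiorthogonal decomposition of $\mathsf{Coh}(\mathcal X)$ indexed by the rational component lattice $|\mathrm{CL}_{\mathbb Q}(\mathcal X)|$ of [BHIK], and ordered by a quadratic norm. They require $\mathcal X$ to be *quasi-symmetric*: at each closed point, the tangent weights on any line must sum to zero. This fails in general in all three families above. The purpose of this paper is to obtain the decomposition with no condition on the tangent weights.

**1.1.2.** For instance, take a quiver with $n_{ij}$ arrows from $i$ to $j$, and a stability condition which need not be generic. The derived category of semistable representations of dimension $d$ then has a decomposition with terms labelled by

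$$d=d_1+\dots+d_k,\qquad \frac{w_1}{|d_1|}<\dots<\frac{w_k}{|d_k|},$$

in decreasing order of $\sum w_j^2/|d_j|$. The windows have the size belonging to the symmetric quiver with $\max(n_{ij},n_{ji})$ arrows. See Example 3.2.2.

**1.1.3.** Decompositions of this kind originate with Špenko and Van den Bergh [SV1, SV2]. Their theorem [SV2, Theorem 1.1.2] needs no symmetry, but concerns smooth global quotients, and its windows are dilated by factors that vary from term to term. They obtain finer decompositions for quasi-symmetric representations. Beyond global quotients, [BPT] treats quasi-symmetric stacks, and Toda [T2] has since decomposed the limit categories of symmetric stacks along $\Theta$-stratifications.

The decompositions of [BFK, HL1, HL2] are of a different type, as they come from the unstable strata of a stability condition. In that setting, windows for representations that are not quasi-symmetric are studied in [HLK].

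### 1.2 Main results

**1.2.1.** A piecewise linear function $\theta$ on $|\mathrm{CL}_{\mathbb Q}(\mathcal X)|$ defines a window subcategory $\mathsf W_{\mathcal X}(\theta)$. Its objects have weights at least $-\theta(\mu)$, suitably normalized, at every graded point $\mu$. We call $\theta$ *wide* if its bend across each hyperplane is at least the sum of the tangent weights on either of the two rays annihilating that hyperplane (§2.2.3).

The first main result, Theorem 3.1.1, states that every wide function gives a decomposition

$$\mathsf{Coh}(\mathcal X)=\bigl\langle \star_\lambda\,\mathsf W_{\mathcal X_\lambda}(\theta_\lambda)\bigm|\lambda\in|\mathrm{CL}_{\mathbb Q}(\mathcal X)|\bigr\rangle .$$

Here $\theta_\lambda$ is the directional derivative of $\theta+q/2$ at $\lambda$, where $q$ is the quadratic norm. The function giving the windows of [BPT] is wide exactly when $\mathcal X$ is quasi-symmetric, and we then recover their theorem.

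**1.2.2.** The second main result, Theorem 4.1.1, states that wide functions always exist. This is not a local question. The stack need not be a global quotient, and enlarging the window at one closed point forces enlargements at others.

**1.2.3.** In §5 we examine how far these statements can be improved. For a linear quotient by a torus, the decomposition holds for all translates of the window if and only if $\theta$ is wide. Without quasi-symmetry, the window of [BPT] can even fail to be right admissible. We also give counterexamples when quasi-smoothness, the good moduli space, or the norm is absent. We prove necessity of wideness only for tori, and we do not claim that the terms are indecomposable.

**1.2.4.** Several ingredients are taken from earlier work. The partition of weight space and the ordering by the norm are from [BPT]. Computing Hall induction by Koszul complexes and the Borel–Weil–Bott theorem goes back to [SV1, HLS]. The treatment of weights on quasi-smooth stacks follows [HL2, T1, BPT].

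The proof is organized differently from that of [BPT]. It does not pass through the smooth case or Koszul duality. We attach to each coherent complex a finite set of *types* in the component lattice, and remove the largest type using a partial left adjoint of Hall induction.

Windows are introduced in §2. The two main results are proved in §3 and §4.

### Notations and conventions

We work over $\mathbb C$, with the conventions of [BPT]. In particular, all functors are derived, reductive groups may be disconnected, and *qca* means quasi-compact with affine stabilizers. In a semiorthogonal decomposition there are no morphisms from right to left.

We write $t_+=\max(t,0)$. Sums over weights are taken with multiplicities, which may be negative. A function on a rational vector space is *piecewise linear* if it is linear, with rational coefficients, on each cone of a finite complete rational fan.

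## 2 Windows

### 2.1 Charts

**2.1.1. The setting.** In §§2–4, $\mathcal X$ is a quasi-smooth qca derived stack whose classical truncation has separated diagonal. It has a good moduli space $X$ and a quadratic norm $q$ on graded points, and we write $|\lambda|^2=q(\lambda)$.

Each $\lambda\in|\mathrm{CL}_{\mathbb Q}(\mathcal X)|$ gives components of the stacks of graded and filtered points, and a Hall induction functor:

$$\mathcal X_\lambda\xleftarrow{\ \mathrm{gr}\ }\mathcal X_\lambda^+\xrightarrow{\ \mathrm{ev}\ }\mathcal X,\qquad \star_\lambda=\mathrm{ev}_*\,\mathrm{gr}^* .$$

The stack $\mathcal X_\lambda$ again satisfies our assumptions, and $\star_\lambda$ preserves $\mathsf{Coh}$. The correspondence commutes with étale base change on $X$. See [BPT, §3.1 and Lemma 3.4.5]. We write $\mathsf{QCoh}(\mathcal X_\lambda)_a$ for the part of $\lambda$-weight $a\in\mathbb Q$.

For a closed point $x$, let $G_x$ be its stabilizer, $T_x$ a maximal torus, $\Lambda_x$ the cocharacter lattice, and $\mathfrak t_x=\Lambda_x\otimes\mathbb Q$. There is a map $\mathfrak t_x\to|\mathrm{CL}_{\mathbb Q}(\mathcal X)|$, whose preimages we call *lifts*. Let $\mathrm{wt}_x$ be the multiset of non-zero $T_x$-weights of the virtual representation $\mathbb T_{\mathcal X}|_x$.

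**2.1.2. Charts.** A *chart* at $x$ consists of a smooth affine scheme $U$ with an action of $G=G_x$ and a fixed point $0$, a representation $O$, and an equivariant map $U\to O$ vanishing at $0$. Its derived zero locus $j\colon Z\to U$ comes with an étale map $Z/\!/G\to X$ and an identification

$$Z/G\simeq\mathcal X\times_X (Z/\!/G)$$

sending $0$ to $x$. Charts exist by [BPT, Lemma 4.2.3], which rests on [AHPS, HL2]. Put $V=T_0U$.

For a cocharacter $\lambda$, let $L\subset P\subset G$ be its Levi and parabolic subgroups, and $U^\lambda\subset U^+\subset U$ its fixed and attracting loci. Over the chart, the correspondence of §2.1.1 is given by

$$Z^\lambda/L\longleftarrow Z^+/P\longrightarrow Z/G .$$

Here $Z^\lambda$ and $Z^+$ are the derived zero loci of $U^\lambda\to O^\lambda$ and $U^+\to O^{\geq0}$. Superscripts such as $\geq 0$ refer to $\lambda$-weights.

We call a chart *small* if $O=\mathrm H^1(\mathbb T_{\mathcal X}|_x)$ and every $Z^\lambda$ is connected.

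**2.1.3. Lemma.** *(i) Every closed point has a small chart.*

*(ii) Every closed point of $\mathcal X_\lambda$ is given by a closed point $x\in\mathcal X$ and a lift of $\lambda$ to $\mathfrak t_x$.*

*Proof.* We use two results of Luna [L, Theorem and Corollary 1]: the map $U^\lambda/\!/L\to U/\!/G$ is finite, and a point of $U^\lambda$ with closed $L$-orbit has closed $G$-orbit. Thus $\{0\}$ is the only closed $L$-orbit in $Z^\lambda$ over the image of $0$ in $Z/\!/G$. This gives (ii), on taking a chart at the closed point of the relevant fibre of $\mathcal X\to X$.

For (i), split off from $O$ the image of the differential at $0$. Replace $U$ by the zero locus of that component, and shrink so that it is smooth. This achieves the condition on $O$.

The union of the irreducible components of $Z^\lambda$ missing $0$ is closed and $L$-stable. Its image in $Z/\!/G$ is therefore closed and misses the image of $0$. Only finitely many such images occur. Invert an invariant function that vanishes on them but not at $0$. ∎

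**2.1.4. A finite atlas.** Fix a small chart at every closed point, and choose $x_1,\dots,x_n$ whose charts cover $X$. We abbreviate the subscript $x_i$ to $i$. By smallness, every element of $|\mathrm{CL}(\mathcal X)|$ lifts to some $\Lambda_i$.

Any closed point $x$ is the image of some $z\in Z_i$, and $G_x$ is the stabilizer of $z$. After moving $z$ in its orbit, $T_x$ is the identity component of the stabilizer of $z$ in $T_i$. Only finitely many subtori of $T_i$ arise in this way. The weights of $\mathfrak g_x$ and $O_x$ form submultisets of the restricted weights of $\mathfrak g_i$ and $O_i$.

Since each $Z_i^\mu$ is connected, the inclusion $\mathfrak t_x\subset\mathfrak t_i$ commutes with the maps to $|\mathrm{CL}_{\mathbb Q}(\mathcal X)|$. For the same reason, $\mathrm{wt}_x$ is the non-zero part of the restriction of $\mathrm{wt}_i$.

### 2.2 Window subcategories

**2.2.1. Weights.** Let $E\in\mathsf{Coh}(\mathcal X)$ and $\mu\colon */\mathbb G_m\to\mathcal X$. Extend $\mu$ to a quasi-smooth map $\nu\colon O[-1]/\mathbb G_m\to\mathcal X$, let $\mathrm{pr}$ be the projection to $*/\mathbb G_m$, and set

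$$m_E(\mu)=-\min\mathrm{Wt}(\mathrm{pr}_*\nu^*E)-\sum_{o\in\mathrm{wt}(O)}o_+\ \in\ \mathbb Z\cup\{-\infty\}.$$

Here $\mathrm{Wt}$ is the set of weights in cohomology.

This number is independent of $\nu$. Indeed, by the proof of [BPT, Lemma 4.1.2], which uses no symmetry, every $\nu$ factors through the minimal extension by a linear surjection $O\to\mathrm H^1(\mu^*\mathbb T_{\mathcal X})$. A kernel $K$ multiplies $\mathrm{pr}_*\nu^*E$ by $\mathrm{Sym}(K^\vee[1])$, and the last sum compensates for this. We extend $m_E$ to rational $\mu$ by homogeneity.

In a chart, base change gives, at a point $z\in Z^\mu$,

$$m_E(\mu)=-\min\mathrm{Wt}_\mu(j_*E|_z)-\sum_{o\in\mathrm{wt}(O)}o(\mu)_+ .\tag{1}$$

Since $j_*E$ is perfect, $m_E$ is upper semicontinuous on each $\mathcal X_\lambda$. By Lemma 2.1.3, *an upper bound for $m_E$ on $\mathcal X_\lambda$ can be checked at closed points of $\mathcal X$.*

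We write $E_x=j_*E|_0$. This is a perfect complex of $G_x$-representations, and $E=0$ if all $E_x$ vanish.

**2.2.2. Windows.** A function $\theta\colon|\mathrm{CL}_{\mathbb Q}(\mathcal X)|\to\mathbb Q$ is *piecewise linear* if it is so on every $\mathfrak t_x$. Define

$$\mathsf W_{\mathcal X}(\theta)=\{E\in\mathsf{Coh}(\mathcal X)\mid m_E(\mu)\leq\theta(\mu)\text{ for all graded points }\mu\}.$$

A graded point $\mu$ of $\mathcal X_\lambda$ commutes with $\lambda$, so $\lambda+\epsilon\mu\in|\mathrm{CL}_{\mathbb Q}(\mathcal X)|$ is defined for rational $\epsilon$. We obtain a piecewise linear function on $|\mathrm{CL}_{\mathbb Q}(\mathcal X_\lambda)|$ by setting

$$\theta_\lambda(\mu)=\lim_{\epsilon\to0^+}\frac{\theta(\lambda+\epsilon\mu)-\theta(\lambda)}{\epsilon}+q(\lambda,\mu).$$

**2.2.3. Wide functions.** For each line $\ell\subset\mathfrak t_x^\vee$, choose a generator $\chi_\ell$. Write the sums of the elements of $\mathrm{wt}_x$ on its two rays as $a_\ell^+\chi_\ell$ and $-a_\ell^-\chi_\ell$. The function

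$$\theta_x^{\min}(\mu)=\frac12\sum_\ell\max(a_\ell^+,a_\ell^-)\,|\chi_\ell(\mu)|$$

does not depend on the generators.

A piecewise linear function $\theta$ is **wide** if $\theta-\theta^{\min}_x$ is convex on $\mathfrak t_x$ for every closed point $x$.

The functions $\theta_x^{\min}$ need not glue, because distinct lines can merge on restriction to a subtorus.

**2.2.4. Lemma.** *(i) It suffices to check wideness at $x_1,\dots,x_n$.*

*(ii) If $\theta$ is wide, then so are $\theta_\lambda$, the function $\mu\mapsto\theta(-\mu)$, and $\theta-\delta$ for any linear $\delta$.*

*Proof.* Let $\mathfrak t_x\subset\mathfrak t_i$ be as in §2.1.4. If several lines restrict to the same line, choose generators with the same restriction. Their coefficients $a^\pm$ then add. Since $\max(\sum a^+,\sum a^-)\leq\sum\max(a^+,a^-)$, the function $\theta_i^{\min}|_{\mathfrak t_x}-\theta_x^{\min}$ is convex. This proves (i).

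The tangent weights of $\mathcal X_\lambda$ are those vanishing on $\lambda$. So the directional derivative of $\theta_x^{\min}$ at $\lambda$ is, up to a linear function, the corresponding function for $\mathcal X_\lambda$. Directional derivatives of convex functions are convex, so $\theta_\lambda$ is wide. The other claims are immediate. ∎

**2.2.5. The quasi-symmetric case.** Put

$$\theta^{\mathrm{half}}_{\mathcal X}(\mu)=\frac12\sum_{v\in\mathrm{wt}(\mu^*\mathbb T_{\mathcal X})}(-v)_+ .$$

The window of [BPT, §4.1.1] with parameter $\delta$ is $\mathsf W_{\mathcal X}(\theta^{\mathrm{half}}_{\mathcal X}-\delta)$, since the upper bound imposed there for $\mu$ is the lower bound for $-\mu$. Up to a linear function,

$$\theta^{\mathrm{half}}_{\mathcal X}-\theta_x^{\min}=-\frac14\sum_\ell|a_\ell^+-a_\ell^-|\,|\chi_\ell| .$$

Hence $\theta_{\mathcal X}^{\mathrm{half}}-\delta$ is wide if and only if $\mathcal X$ is quasi-symmetric. In that case

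$$(\theta_{\mathcal X}^{\mathrm{half}}-\delta)_\lambda=\theta^{\mathrm{half}}_{\mathcal X_\lambda}-\delta_\lambda,\qquad \delta_\lambda=\delta-\frac12\sum_{v(\lambda)>0}v-q(\lambda,-),$$

and $\delta_\lambda$ is the parameter used in [BPT].

## 3 The decomposition

### 3.1 The statement

**3.1.1. Theorem.** *Let $\mathcal X$ be as in §2.1.1, and let $\theta$ be wide. Then $\star_\lambda$ is fully faithful on $\mathsf W_{\mathcal X_\lambda}(\theta_\lambda)$ for each $\lambda$, and there is a semiorthogonal decomposition*

$$\mathsf{Coh}(\mathcal X)=\Bigl\langle\star_\lambda\,\mathsf W_{\mathcal X_\lambda}(\theta_\lambda)\Bigm|\lambda\in|\mathrm{CL}_{\mathbb Q}(\mathcal X)|\Bigr\rangle$$

*in decreasing order of $|\lambda|$. Moreover:*

*(i) For $\lambda\neq\lambda'$, there are no morphisms from the term $\lambda$ to the term $\lambda'$ unless $|\lambda|>|\lambda'|$ and both lift to the same $\mathfrak t_x$.*

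*(ii) Each term is admissible and $\mathsf{Perf}(X)$-linear.*

*(iii) For $t\geq0$, the terms with $|\lambda|\leq t$ generate the subcategory of those $E$ with $m_E(\mu)\leq\theta(\mu)+t|\mu|$ for all $\mu$.*

The proof is given in §3.3. By §2.2.5, the theorem contains [BPT, Theorems 3.2.3 and 4.1.3]. By Theorem 4.1.1, it applies to every stack in §2.1.1.

### 3.2 Examples

**3.2.1. Example. Quotient stacks.** Let $G$ be reductive. A Weyl-invariant positive-definite rational form on its cocharacters gives a quadratic norm on any $U/G$. So we obtain a decomposition whenever $U$ is a separated quasi-smooth derived algebraic space of finite type with a good quotient.

If $U$ is a representation, Lemma 2.2.4 shows that we may take $\theta=\theta_0^{\min}-\delta$ for any rational character $\delta$ of $G$.

**3.2.2. Example. Quivers and surfaces.** Let $\mathcal M(\gamma)$ be the stack of semistable objects of class $\gamma$, either for a quiver or for Gieseker stability on a surface. Let $\chi$ be the Euler form, and let $r$ be the total dimension or the multiplicity. For a graded object $\mu$ with pieces of classes $\gamma_m$, put $q(\mu)=\sum m^2r(\gamma_m)$.

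Choose a symmetric rational bilinear form $\beta$ with $\beta(S,S')\geq-\chi(S,S')$ for all stable factors $S,S'$ that occur. For a quiver, one can take

$$\beta(d,d')=\sum_{i,j}\max(n_{ij},n_{ji})\,d(i)\,d'(j)-\sum_id(i)\,d'(i).$$

For a surface, one can take a large multiple of $r\otimes r$, since only finitely many classes occur. Define

$$\theta^\beta(\mu)=\frac12\sum_{m<m'}(m'-m)\,\beta(\gamma_m,\gamma_{m'}).$$

At a closed point $S_1\oplus\dots\oplus S_l$, the weight $\mu_j-\mu_i$ has multiplicity $-\chi(S_i,S_j)$, while $\theta^\beta=\frac12\sum_{i<j}\beta(S_i,S_j)|\mu_i-\mu_j|$. So $\theta^\beta$ is wide, and we obtain

$$\mathsf{Coh}(\mathcal M(\gamma))=\biggl\langle\mathsf W_{\prod_j\mathcal M(\gamma_j)}\Bigl(\sum_j(\theta^\beta_j-\delta_j)\Bigr)\biggm|\frac{w_1}{r(\gamma_1)}<\dots<\frac{w_k}{r(\gamma_k)}\biggr\rangle ,$$

in decreasing order of $\sum w_j^2/r(\gamma_j)$. Here $w_j\in\mathbb Q$, and $\gamma=\sum\gamma_j$ runs through decompositions into non-zero classes of the same slope or reduced Hilbert polynomial. The function $\theta_j^\beta$ is $\theta^\beta$ on the $j$-th factor, and

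$$\delta_j(\mu)=\sum_m m\biggl(\frac{w_j\,r(\gamma_{j,m})}{r(\gamma_j)}+\frac12\,\beta\Bigl(\gamma_{j,m},\ \sum_{i<j}\gamma_i-\sum_{i>j}\gamma_i\Bigr)\biggr).$$

Unlike in [BPT, Examples 3.3.2 and 4.4.7], the stability condition need not be generic.

### 3.3 Proof of the decomposition

When working in the chart at a closed point $x$, we drop the subscript $x$. We use the same letter for $\lambda$ and for a chosen lift of it.

**3.3.1. Shifted weights.** Let $W$ be the Weyl group of $G^\circ$, and $\rho$ the half sum of positive roots. For a perfect complex $R$ of $G$-representations, put

$$S_G(R)=\{-\pi(w+\rho)\}\subset\mathfrak t^\vee ,$$

where $\pi\in W$ and $w$ runs through the highest weights of the $G^\circ$-constituents of $\mathrm H^\bullet(R)$. Let $\alpha$ run through the roots and $o$ through the weights of $O$, and set

$$\rho_\lambda=\frac12\sum_{\alpha(\lambda)>0}\alpha,\qquad o_\lambda=\sum_{o(\lambda)>0}o,\qquad c(\mu)=\frac12\sum_\alpha\alpha(\mu)_++\sum_oo(\mu)_+ .$$

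We use the following standard facts, where $R$ and $\tau$ are irreducible representations of $G^\circ$ and $L^\circ$.

- **(R1)** The lowest $\lambda$-weight of $R$ is $\rho_\lambda(\lambda)-\max_{s\in S_G(R)}s(\lambda)$. If $R_0$ is this weight space, then $S_L(R_0)+\rho_\lambda$ consists of elements of $S_G(R)$ attaining the maximum.
- **(R2)** (Borel–Weil–Bott.) We have $S_G(\mathrm{Ind}_{P^\circ}^{G^\circ}\tau)\subset W\cdot(S_L(\tau)+\rho_\lambda)$. Suppose that $s(\alpha^\vee)>0$ for all $s\in S_L(\tau)+\rho_\lambda$ and all $\alpha$ with $\alpha(\lambda)>0$. Then the induction is irreducible, lies in degree $0$, and has lowest $\lambda$-weight space $\tau$.
- **(R3)** For any representation $\tau'$ of $L^\circ$, we have $S_L(\tau\otimes\tau')\subset S_L(\tau)-\mathrm{wt}(\tau')$.

By (1) and (R1), for $\mu\in\mathfrak t$ we have

$$m_E(\mu)=\max_{s\in S_G(E_x)}s(\mu)-c(\mu).\tag{2}$$

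Put $h=\theta+c$, and let $N$ be the multiset of weights of $V\oplus O^\vee$. The next lemma is the place where wideness enters.

**3.3.2. Lemma.** *For every $\lambda\in\mathfrak t$, the function $h-\sum_{n\in N,\,n(\lambda)<0}n_+$ is convex.*

*Proof.* Choose a generic $\nu$ near $-\lambda$. Up to a linear function, $\sum_{v\in\mathrm{wt}_x,\,v(\nu)>0}v_+$ equals $\frac12\sum_\ell a_\ell^\pm|\chi_\ell|$ for some choice of signs. By wideness, the following function is convex:

$$\theta-\sum_{v\in\mathrm{wt}(V),\,v(\nu)>0}v_++\sum_{\alpha(\nu)>0}\alpha_++\sum_{o(\nu)>0}o_+ .$$

For any linear form $u$, the difference $u_+-(-u)_+$ is linear. So the displayed function equals $h-\sum_{n\in N,\,n(\nu)>0}n_+$ up to a linear function. Finally, $n(\lambda)<0$ implies $n(\nu)>0$. ∎

**3.3.3. Types.** Taking $\lambda=0$ shows that $h$ is convex. It is therefore the support function of a rational polytope $\nabla\subset\mathfrak t^\vee$, invariant under $\mathrm N_G(T)$. Let $\nabla^\lambda$ be the face on which $\lambda$ is maximal, and put

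$$\Delta_\lambda=\nabla^\lambda+q(\lambda,-).$$

A point $u\in\nabla$ is the nearest point of $\nabla$ to $u+q(\lambda,-)$ exactly when $u\in\nabla^\lambda$. Thus each $s\in\mathfrak t^\vee$ lies in a unique $\Delta_\lambda$, and $|\lambda|$ is the distance from $s$ to $\nabla$. We call $\lambda$ the *type* of $s$. The map $s\mapsto\lambda$ is $\mathrm N_G(T)$-equivariant, and is given by finitely many rational affine maps.

The *types of an object* $E\in\mathsf{Coh}(\mathcal X)$ are the images in $|\mathrm{CL}_{\mathbb Q}(\mathcal X)|$ of the types of the elements of $S_G(E_x)$, over all closed points $x$.

**3.3.4. Lemma.** *(i) If $s$ has type $\lambda'$ and $|\lambda'|\leq|\lambda|$, then $s(\lambda)\leq h(\lambda)+|\lambda|^2$, with equality if and only if $\lambda'=\lambda$.*

*(ii) Let $s$ have type $\lambda$, and let $n_J$ be the sum of a non-empty submultiset $J$ of $\{n\in N\mid n(\lambda)<0\}$. Then the type of $s+n_J$ has norm less than $|\lambda|$.*

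*(iii) If $s$ has type $\lambda$ and $\alpha(\lambda)>0$, then $s(\alpha^\vee)>0$.*

*Proof.* For (i), write $s=u+q(\lambda',-)$. Use $u(\lambda)\leq h(\lambda)$ and the Cauchy–Schwarz inequality.

Now let $s=u+q(\lambda,-)$ with $u\in\nabla^\lambda$. Lemma 3.3.2 gives a polytope $\nabla'$ with

$$\nabla=\nabla'+\sum_{n(\lambda)<0}[0,n].$$

On each of these segments, $\lambda$ is maximal only at $0$. So $u\in\nabla'$, and hence $u+n_J\in\nabla$. This point has distance $|\lambda|$ from $s+n_J$. It is not the nearest point, because $n_J(\lambda)<0$ shows that it is not in $\nabla^\lambda$. This proves (ii).

For (iii), the reflection of $u$ in $\alpha$ lies in $\nabla$, which gives $u(\alpha^\vee)\alpha(\lambda)\geq0$. Also $q(\lambda,\alpha^\vee)=\alpha(\lambda)|\alpha^\vee|^2/2>0$. ∎

**3.3.5. Lemma.** *The types of a given object have bounded norm. Only finitely many elements of $|\mathrm{CL}_{\mathbb Q}(\mathcal X)|$ of bounded norm are types of objects.*

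*Proof.* On each of the $n$ charts of §2.1.4, $j_*E$ lies in the thick subcategory generated by $R\otimes\mathcal O_U$ for a single representation $R$. By (1), there is a constant $C$ with $m_E(\mu)-\theta(\mu)\leq C|\mu|$ for all graded points $\mu$. If $\lambda$ is a type of $E$ at $x$, then (2) gives $m_E(\lambda)\geq\theta(\lambda)+|\lambda|^2$. Hence $|\lambda|\leq C$.

By §2.1.4, the triples $(\Lambda_x,q,\nabla_x)$ fall into finitely many isomorphism classes. Shifted weights lie in $\frac12\Lambda_x^\vee$, so all types have a common denominator. Each of them lifts, with this denominator, to one of $\mathfrak t_1,\dots,\mathfrak t_n$. The second claim follows. ∎

**3.3.6. The window on $\mathcal X_\lambda$.** Abbreviate $\mathsf W_\lambda=\mathsf W_{\mathcal X_\lambda}(\theta_\lambda)$. For $F\in\mathsf{Coh}(\mathcal X_\lambda)$ and a lift $\lambda\in\mathfrak t_x$, let $F_{x,\lambda}$ be the fibre at $0$ of the pushforward of $F$ along $Z^\lambda\to U^\lambda$.

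The support function of $\nabla^\lambda$ is the directional derivative of $h$ at $\lambda$. The directional derivative of $c$ is $c_L+\rho_\lambda+o_\lambda$, where $c_L$ is the analogue of $c$ for $(L,O^\lambda)$. Applying (2) to $\mathcal X_\lambda$, and using Lemma 2.1.3, we find that

$$F\in\mathsf W_\lambda\iff S_L(F_{x,\lambda})+\rho_\lambda+o_\lambda\subset\Delta_\lambda\ \text{ for all }x\text{ and all lifts }\lambda.\tag{3}$$

Put

$$a=-\theta(\lambda)-|\lambda|^2,\qquad b=a-o_\lambda(\lambda),\qquad d=\dim O^{>0}.$$

Pairing (3) with $\lambda$ shows that $\mathsf W_\lambda\subset\mathsf{Coh}(\mathcal X_\lambda)_a$.

We next construct a partial left adjoint of Hall induction, which extracts a *leading term*. The weight argument is modelled on the baric decompositions of [HL1, HL2].

**3.3.7. Lemma.** *Let $E\in\mathsf{Coh}(\mathcal X)$ satisfy $m_E\leq-a$ on $\mathcal X_\lambda$. Then there is an object $\mathrm{lt}_\lambda E\in\mathsf{Coh}(\mathcal X_\lambda)_a$ with*

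$$\mathrm{Hom}(E,\star_\lambda F)\simeq\mathrm{Hom}(\mathrm{lt}_\lambda E,F),$$

*naturally in $F\in\mathsf{QCoh}(\mathcal X_\lambda)_a$. For every $x$ and every lift of $\lambda$,*

$$(\mathrm{lt}_\lambda E)_{x,\lambda}\simeq(E_x)_b\otimes\det O^{>0}[-d],\tag{4}$$

*where $(-)_b$ is the part of $\lambda$-weight $b$.*

*Proof.* We first work in a chart. There $\mathcal X_\lambda$ becomes a finite disjoint union over conjugacy classes of lifts, and we treat one lift at a time.

Put $Y=U^+\times_{U^\lambda}Z^\lambda$. The map $\mathrm{gr}$ factors as

$$Z^+/P\xrightarrow{\ i\ }Y/P\xrightarrow{\ p\ }Z^\lambda/L ,$$

and $p$ has a section $\sigma$. The map $i$ is the derived zero locus of a map $Y\to O^{>0}$, so $i^!=i^*\otimes\det O^{>0}[-d]$. Hence

$$\mathrm{Hom}(E,\star_\lambda F)\simeq\mathrm{Hom}_{Y/P}(M,p^*F),\qquad M=i_*\mathrm{ev}^*E\otimes\det O^{>0}[-d].$$

*The weights of $\sigma^*M$.* The $O^{<0}$-component of $U\to O$ vanishes on $U^+$. So, $L$-equivariantly,

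$$\mathcal O(Z\times_UU^+)=\mathcal O(Z^+)\otimes A,\qquad A=\mathrm{Sym}((O^{<0})^\vee[1]).$$

Thus $\mathrm{ev}^*E$ is obtained from $E|_{Z\times_UU^+}$ by applying $-\otimes_A\mathbb C$. The Koszul resolution of $\mathbb C$ gives the pushforward of $\sigma^*M$ to $U^\lambda$ an exhaustive increasing filtration with graded pieces

$$j_*E|_{U^\lambda}\otimes\det O^{>0}[-d]\otimes\mathrm{Sym}^k((O^{<0})^\vee[2]),\qquad k\geq0 .$$

By (1) and the hypothesis, the piece $k=0$ has weights $\geq a$. The other pieces then have weights $>a$. Therefore $\sigma^*M$ has weights $\geq a$, and $\mathrm{lt}_\lambda E:=(\sigma^*M)_a$ is coherent and satisfies (4).

*The universal property.* We claim that $\mathrm{Hom}_{Y/P}(M,K)=0$ whenever the underlying module of $K$ has weights $<a$. By descent along $Y/L\to Y/P$, this complex is the totalization of the complexes

$$\mathrm{Hom}_{Y/L}\bigl(M,K\otimes\mathcal O(P/L)^{\otimes k}\bigr).$$

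Since $\mathcal O(P/L)$ has weights $\leq0$, it suffices to prove the claim on $Y/L$.

The algebra $\mathcal O(Y)$ has weights $\leq0$, with weight zero part $\mathcal O(Z^\lambda)$. So $K$ is the limit of its quotients $K/K_{\leq-k}$. Each quotient is a finite extension of $\mathcal O(Z^\lambda)$-modules of weights $<a$. These receive no morphisms from $M$, by adjunction and the weight bound on $\sigma^*M$. The claim follows.

Both $p^*F$ and $\sigma_*F$ have weights $\leq a$, and the natural map $p^*F\to\sigma_*F$ is an isomorphism in weight $a$. Applying the claim to its cone gives

$$\mathrm{Hom}(M,p^*F)\simeq\mathrm{Hom}(\sigma^*M,F)\simeq\mathrm{Hom}(\mathrm{lt}_\lambda E,F).$$

*Gluing.* We have shown that over a chart, the category of pairs $(F,\,E\to\star_\lambda F)$ has an initial object. Pullback along an affine étale map $g$ of good moduli spaces preserves such initial objects, because $\star_\lambda g_*\simeq g_*\star_\lambda$. By étale descent, they glue to an initial object over $X$. ∎

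Let $\mathcal C_\lambda\subset\mathsf{Coh}(\mathcal X)$ be the thick subcategory of objects whose types all have norm at most $|\lambda|$. By (2) and Lemma 3.3.4(i), its objects satisfy the hypothesis of Lemma 3.3.7. So $\mathrm{lt}_\lambda$ is an exact functor on $\mathcal C_\lambda$.

**3.3.8. Lemma.** *For $E\in\mathcal C_\lambda$, we have $\mathrm{lt}_\lambda E\in\mathsf W_\lambda$. This object vanishes if and only if $\lambda$ is not a type of $E$.*

*Proof.* Fix $x$ and a lift $\lambda$. Note that $b=\rho_\lambda(\lambda)-h(\lambda)-|\lambda|^2$. Let $R$ be a $G^\circ$-constituent of $\mathrm H^\bullet(E_x)$. By (R1) and Lemma 3.3.4(i), $R_b\neq0$ exactly when $S_G(R)$ meets $\Delta_\lambda$, and then $S_L(R_b)+\rho_\lambda\subset\Delta_\lambda$. Both claims follow from (3) and (4). ∎

Below, $\dim$ denotes the total dimension of cohomology.

**3.3.9. Lemma.** *Let $F\in\mathsf W_\lambda$. Every type of $\star_\lambda F$ either equals $\lambda$ or has norm less than $|\lambda|$. For every $x$ and every lift of $\lambda$,*

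$$\dim\,(\mathrm{lt}_\lambda\star_\lambda F)_{x,\lambda}=\dim F_{x,\lambda}.\tag{5}$$

*Proof.* By base change, $(\star_\lambda F)_x$ is a direct sum of complexes $\mathrm{Ind}_P^GQ$, one for each $G$-conjugacy class of lifts. Here $Q$ is the fibre at $0$ of the pushforward of $\mathrm{gr}^*F$ along $Z^+\to U$.

The Koszul filtrations for $Z^+\to Y$ and $U^+\to U$ give $Q$ a finite $L$-equivariant filtration. Its graded pieces are shifts of

$$F_{x,\lambda}\otimes\textstyle\bigwedge^k(V^{<0})^\vee\otimes\bigwedge^l(O^{>0})^\vee .$$

The piece $Q_0$ with $(k,l)=(0,d)$ has $\lambda$-weight $b$, and all other pieces have larger weights. Filtering $Q$ by $\lambda$-weights therefore gives an exact triangle $Q'\to Q\to Q_0$ of $P$-complexes.

By (3) and (R3),

$$S_L(Q_0)+\rho_\lambda\subset\Delta_\lambda,\qquad S_L(Q')+\rho_\lambda\subset\bigcup_{J\neq\varnothing}(\Delta_\lambda+n_J),$$

with $J$ as in Lemma 3.3.4(ii).

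As a $G^\circ$-complex, $\mathrm{Ind}_P^G(-)$ is the sum of the translates of $\mathrm{Ind}_{P^\circ}^{G^\circ}(-)$ by representatives $g\in\mathrm N_G(T)$ of $G/G^\circ L$. By (R2) and Lemma 3.3.4(ii), the shifted weights of $\mathrm{Ind}_P^GQ'$ have types of norm less than $|\lambda|$. Those of the $g$-summand of $\mathrm{Ind}_P^GQ_0$ have types in $Wg\lambda$. This proves the first claim.

For (5), fix a lift $\lambda$. As in Lemma 3.3.8, only constituents having a shifted weight of type exactly $\lambda$ contribute to weight $b$. This excludes $Q'$ and all non-conjugate lifts. It also excludes every $g\notin G^\circ L$, since for these $\lambda\notin Wg\lambda$.

What remains is $\mathrm{Ind}_{P^\circ}^{G^\circ}Q_0$. By (R2) and Lemma 3.3.4(iii), its part of weight $b$ is $Q_0$. Now (4) gives (5). ∎

**3.3.10. Semiorthogonality.** Let $\lambda\neq\lambda'$, $F\in\mathsf W_\lambda$ and $F'\in\mathsf W_{\lambda'}$. Suppose that $|\lambda|\leq|\lambda'|$. By Lemma 3.3.9, $\star_\lambda F$ lies in $\mathcal C_{\lambda'}$ and does not have $\lambda'$ as a type. By Lemmas 3.3.7 and 3.3.8,

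$$\mathrm{Hom}(\star_\lambda F,\star_{\lambda'}F')\simeq\mathrm{Hom}(\mathrm{lt}_{\lambda'}\star_\lambda F,F')=0 .$$

If instead $\lambda$ and $\lambda'$ never lift to the same $\mathfrak t_x$, then on each chart one of the two induced objects vanishes. This proves (i).

**3.3.11. Full faithfulness.** By Lemmas 3.3.8 and 3.3.9, $\Psi=\mathrm{lt}_\lambda\star_\lambda$ is an exact endofunctor of $\mathsf W_\lambda$. We must show that the counit $\varepsilon\colon\Psi F\to F$ is invertible.

The unit is a section of $\star_\lambda\varepsilon$, so $\Psi\varepsilon\colon\Psi^2F\to\Psi F$ is a split epimorphism. By (5), its source and target have fibres of equal dimension at each closed point. It is therefore an isomorphism, and $\Psi(\mathrm{cone}\,\varepsilon)=0$. Applying (5) to $\mathrm{cone}\,\varepsilon\in\mathsf W_\lambda$ shows that the cone vanishes.

**3.3.12. Generation.** Let $E\neq0$. By Lemma 3.3.5, $E$ has finitely many types. Choose one, $\lambda$, of largest norm, and complete the unit to an exact triangle

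$$E'\longrightarrow E\longrightarrow\star_\lambda\,\mathrm{lt}_\lambda E .\tag{6}$$

The last object lies in $\star_\lambda\mathsf W_\lambda$, and all three lie in $\mathcal C_\lambda$.

Applying $\mathrm{lt}_\lambda$ to the unit gives a section of the counit, which is invertible by §3.3.11. Thus $\mathrm{lt}_\lambda E'=0$, so $\lambda$ is not a type of $E'$. By Lemma 3.3.9, any type of $E'$ that is not a type of $E$ has norm less than $|\lambda|$.

By Lemma 3.3.5, repeating this step leads after finitely many steps to an object with no types, which is zero. This proves generation.

The same argument, with Lemma 3.3.9, shows that the terms with $|\lambda|\leq t$ generate exactly the objects whose types have norm at most $t$. A point $s$ lies within distance $t$ of $\nabla$ if and only if $s(\mu)\leq h(\mu)+t|\mu|$ for all $\mu$. By (2), this gives (iii).

**3.3.13. Linearity and admissibility.** Tensoring with a perfect complex from $X$ introduces no new weights in (1). Linearity follows from the projection formula.

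The subcategory $\mathsf W_{\mathcal X}(\theta)$ is the rightmost part of the decomposition, so it is right admissible. Consider the duality $\mathbb D=\mathcal Hom(-,\mathcal O_{\mathcal X})$ of $\mathsf{Coh}(\mathcal X)$. In a chart,

$$j_*\mathbb DE\simeq(j_*E)^\vee\otimes\det O^\vee[\dim O],$$

so $m_{\mathbb DE}(\mu)=m_E(-\mu)$ by (1). Hence $\mathbb D$ takes $\mathsf W_{\mathcal X}(\theta)$ to the window of the wide function $\mu\mapsto\theta(-\mu)$. It follows that $\mathsf W_{\mathcal X}(\theta)$ is also left admissible.

By Lemma 2.2.4, the same applies to $\mathsf W_\lambda\subset\mathsf{Coh}(\mathcal X_\lambda)$. Finally, $\star_\lambda\colon\mathsf{Coh}(\mathcal X_\lambda)_a\to\mathsf{Coh}(\mathcal X)$ has both adjoints by [BPT, Lemma 4.2.4], which has no symmetry hypothesis. So $\star_\lambda\mathsf W_\lambda$ is admissible, and Theorem 3.1.1 is proved. ∎

### 3.4 For matrix factorizations

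Let $\mathcal X$ be smooth, and let $f$ be a function with derived zero locus $\mathcal X_0$. As in [BPT], put $\mathsf{MF}(\mathcal X,f)=\mathsf{Coh}(\mathcal X_0)/\mathsf{Perf}(\mathcal X_0)$. Let $\mathsf M_{\mathcal X,f}(\theta)$ be the essential image of $\mathsf W_{\mathcal X_0}(\theta)$.

**3.4.1. Corollary.** *If $\theta$ is wide, there is a semiorthogonal decomposition*

$$\mathsf{MF}(\mathcal X,f)=\bigl\langle\star_\lambda\,\mathsf M_{\mathcal X_\lambda,f}(\theta_\lambda)\bigm|\lambda\in|\mathrm{CL}_{\mathbb Q}(\mathcal X)|\bigr\rangle$$

*in decreasing order of $|\lambda|$, with each $\star_\lambda$ fully faithful on the indicated subcategory.*

*Proof.* The stack $\mathcal X_0$ has the same non-zero tangent weights as $\mathcal X$, so Theorem 3.1.1 applies to it. We group together its terms lying over a given $\lambda$, which are mutually orthogonal.

In the charts of $\mathcal X_0$, the representation $O$ is trivial. So $\mathrm{ev}$ is proper and quasi-smooth, and $\mathrm{lt}_\lambda E=(E|_{Z^\lambda})_a$. Thus $\star_\lambda$ and $\mathrm{lt}_\lambda$ preserve perfect complexes, and by (6) the decomposition restricts to $\mathsf{Perf}(\mathcal X_0)$.

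It therefore passes to the Verdier quotient, with terms $\mathsf W_\lambda/(\mathsf W_\lambda\cap\mathsf{Perf})$; compare [O, Proposition 1.10]. The same statement for the rightmost term on $\mathcal X_\lambda$ identifies this quotient with $\mathsf M_{\mathcal X_\lambda,f}(\theta_\lambda)$. ∎

## 4 Existence of wide functions

### 4.1 The statement

**4.1.1. Theorem.** *Every stack as in §2.1.1 admits a wide function. In particular, it admits a decomposition as in Theorem 3.1.1.*

The proof presents the component lattice by finitely many partial isometries, and then solves a problem in convex geometry.

### 4.2 Proof of existence

Given lattices with positive-definite rational forms, a *partial isometry* is an isometry from a saturated sublattice of one onto a saturated sublattice of another. We extend it to the real spans. A family of functions $e_i$ is *invariant* under a partial isometry $\gamma$ from $\Lambda_i$ to $\Lambda_j$ if $e_j\circ\gamma=e_i$ on the domain of $\gamma$.

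**4.2.1. Lemma.** *There is a finite set $\Gamma$ of partial isometries between $\Lambda_1,\dots,\Lambda_n$ such that every $\Gamma$-invariant family of piecewise linear functions descends to $|\mathrm{CL}_{\mathbb Q}(\mathcal X)|$.*

*Proof.* Put $\mathcal U_i=Z_i/G_i$, and cover each $\mathcal U_i\times_{\mathcal X}\mathcal U_j$ by finitely many small charts. After conjugation, the maximal torus of such a chart embeds in both $T_i$ and $T_j$. This identifies two saturated sublattices. The identification is an isometry, because corresponding elements have the same image in $|\mathrm{CL}(\mathcal X)|$. Let $\Gamma$ consist of these maps and the automorphisms of $\Lambda_i$ induced by $\mathrm N_{G_i}(T_i)$.

An invariant family defines a locally constant function $(z,\mu)\mapsto e_i(\mu)$ on the stack of graded points of each $\mathcal U_i$. On the stack of graded points of $\mathcal U_i\times_{\mathcal X}\mathcal U_j$, the two pullbacks agree at one point of each connected component, hence everywhere. So the functions descend along the étale cover. Extend to rational points by homogeneity. ∎

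A convex function *bends along* a hyperplane $H$ if it is not affine on a neighbourhood of any point of $H$. The next proof uses the familiar device of gluing convex functions by taking maxima.

**4.2.2. Lemma.** *Suppose given finitely many lattices $\Lambda_i$ with positive-definite rational forms, a finite set $\Gamma$ of partial isometries, and finitely many rational hyperplanes in each $\Lambda_i\otimes\mathbb R$. Then there is a $\Gamma$-invariant family of convex piecewise linear functions $e_i$ bending along all the given hyperplanes.*

*Proof.* We use induction on the largest rank. On a lattice of rank zero, take $e_i=0$.

*Step 1: enlarging $\Gamma$.* Add to $\Gamma$ the identity maps of the lattices and of the given hyperplanes. Then close it under inverses and composition.

The result is still finite. Indeed, a given sublattice has only finitely many isometric embeddings in each $\Lambda_j$. So, given the domain of a word, there are only finitely many possibilities for the domain after one more letter is applied. Each strict decrease of the domain lowers its rank. Hence only finitely many domains occur, and so only finitely many maps.

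The domains are now closed under intersection, and they include the given hyperplanes.

*Step 2: a covering.* For a non-zero real vector $p$, let $\epsilon(p)$ be the minimum of $\pi/4$ and the angles between $\gamma p$ and $D$. Here $\gamma\in\Gamma$ is defined at $p$, and $D$ is a non-zero domain in the same space as $\gamma p$ that does not contain it. Then $\epsilon(p)$ is positive and constant on $\Gamma$-orbits, and for $\mu\neq0$,

$$\angle(\mu,p)<\epsilon(p)\ \Longrightarrow\ \text{every domain containing }\mu\text{ contains }p.\tag{7}$$

The set of pairs $(\gamma,D)$ in the minimum depends only on the smallest domain $D_0$ containing $p$. So $\epsilon$ is continuous on the set of points with a given $D_0$. This set is open in $D_0$, so its rational points are dense in it.

It follows that the open cones $\{\angle(-,p)<\epsilon(p)/2\}$, for rational $p$, cover all non-zero vectors. By compactness of spheres, it suffices to let $p$ run through a finite union $\Pi$ of $\Gamma$-orbits.

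*Step 3: local functions.* Fix an orbit $\Omega\subset\Pi$. Consider the lattices in the orthogonal complements $p^\perp$, for $p\in\Omega$. Each $\gamma$ defined at $p$ restricts to a partial isometry from $p^\perp$ to $(\gamma p)^\perp$. Each given hyperplane $H\ni p$ gives a hyperplane $H\cap p^\perp$ in $p^\perp$.

Apply the induction hypothesis to these data, and pull back by orthogonal projection. We get convex piecewise linear functions $e_p$ bending along every given $H\ni p$. They satisfy $e_{\gamma p}(\gamma\mu)=e_p(\mu)$ whenever $\gamma$ is defined at $p$ and $\mu$.

Choose a rational $t>0$, depending only on $\Omega$, with

$$\cos\epsilon(p)<\frac1{t|p|}<\cos\frac{\epsilon(p)}2 .$$

Put $f_p=t\,q(p,-)+\eta\,e_p$, with $\eta>0$ rational and depending only on $\Omega$. If $\eta$ is small enough, then for all $\mu\neq0$,

$$f_p(\mu)>|\mu|\ \text{ if }\angle(\mu,p)\leq\epsilon(p)/2,\qquad f_p(\mu)<|\mu|\ \text{ if }\angle(\mu,p)\geq\epsilon(p).$$

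*Step 4: the maximum.* Let $e_i$ be the maximum of the $f_p$ over those $p\in\Pi$ that lie in $\Lambda_i\otimes\mathbb Q$. It is convex and piecewise linear.

Let $\mu\neq0$, and let $p$ attain the maximum at $\mu$. By Steps 2 and 3, $e_i(\mu)>|\mu|$, so $\angle(\mu,p)<\epsilon(p)$.

If $\gamma$ is defined at $\mu$, it is defined at $p$ by (7). Then

$$e_j(\gamma\mu)\geq f_{\gamma p}(\gamma\mu)=f_p(\mu)=e_i(\mu).$$

The same argument for $\gamma^{-1}$ gives equality, so the family is invariant.

If $\mu$ lies on a given hyperplane $H$, then $p\in H$ by (7). Suppose that $e_i$ were affine near $\mu$. Then $f_p-e_i$ would be convex near $\mu$ with a maximum at $\mu$, and so constant near $\mu$. This contradicts the bending of $f_p$ along $H$.

Finally, in positive rank $e_i$ is not affine near $0$, since it is positive at all non-zero vectors. ∎

**4.2.3. Proof of Theorem 4.1.1.** Apply Lemma 4.2.2 to the set $\Gamma$ of Lemma 4.2.1 and to the kernels of the weights in $\mathrm{wt}_i$. This gives a piecewise linear function $e$ on $|\mathrm{CL}_{\mathbb Q}(\mathcal X)|$.

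In each $\mathfrak t_i$, choose a fan on whose cones both $e$ and $\theta_i^{\min}$ are linear. Convexity can be checked across the finitely many walls of this fan. The bend of $e$ is non-negative across every wall, and positive across every wall where $\theta_i^{\min}$ fails to be linear. So $ke-\theta_i^{\min}$ is convex for all $i$ once $k$ is large. By Lemma 2.2.4(i), $ke$ is wide. ∎

## 5 Sharpness

### 5.1 The size of the windows

**5.1.1. Proposition.** *Let $V$ be a representation of a torus $T$, let $q$ be any quadratic norm on $V/T$, and let $\theta$ be piecewise linear. The following are equivalent:*

*(i) The function $\theta$ is wide.*

*(ii) For every rational character $\delta$, the subcategories $\star_\lambda\mathsf W_{V^\lambda/T}((\theta-\delta)_\lambda)$ are semiorthogonal in decreasing order of $|\lambda|$.*

*Proof.* Theorem 3.1.1 shows that (i) implies (ii).

Suppose that $\theta$ is not wide. By Lemma 2.2.4(i), $\theta-\theta_0^{\min}$ fails to be convex across some wall, lying in a hyperplane $\ker\chi$. Choose the sign of $\chi$ so that $a^-\geq a^+$ on the line $\mathbb Q\chi$. Near a general point $\lambda$ of the wall, we then have $\theta=l+k\chi_+$, with $l$ linear and $k<a^-$.

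Define $\nu$ by $q(\nu,-)=\chi$. Choose rationals $0<\epsilon_1<\epsilon_2$ with $k+\epsilon_1+\epsilon_2=a^-$, and put

$$\lambda_1=\lambda+\epsilon_1\nu,\qquad\lambda_2=\lambda-\epsilon_2\nu .$$

After replacing $\lambda$ by a large multiple, these lie in the two chambers adjacent to $\lambda$, both for $\theta$ and for the weight hyperplanes. Since $q(\lambda,\nu)=0$, we have $|\lambda_1|<|\lambda_2|$.

The functions $\theta_{\lambda_1}$ and $\theta_{\lambda_2}$ are linear, with difference $a^-\chi$. This is an integral character, being minus a sum of weights. Take $\delta=\theta_{\lambda_1}$, and let $V_i=V^{\lambda_i\geq0}$. The two terms then contain $\mathcal O_{V_1}$ and $\mathcal O_{V_2}(a^-\chi)$, respectively.

The quotient $K=V_2/(V_1\cap V_2)$ consists of the weights on the ray $\mathbb Q_{<0}\chi$, so $\det K$ has weight $-a^-\chi$. The Koszul resolution gives

$$\mathrm{Ext}^{\dim K}\bigl(\mathcal O_{V_1},\mathcal O_{V_2}(a^-\chi)\bigr)=\mathcal O(V_1\cap V_2)^T\neq0 ,$$

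so (ii) fails. ∎

In particular, the conclusion of [BPT], with its original windows, holds on $V/T$ for all $\delta$ if and only if $V$ is quasi-symmetric. The next example shows that changing the other terms cannot repair this.

**5.1.2. Example. A window that is not admissible.** Let $T=\mathbb G_m^2$ act on $V=\mathbb C^6$ with weights $(1,0)$, $(0,1)$ and $(-1,-1)$, each twice. Let $\delta=(2/3,1/3)$ and $\mathsf W=\mathsf W_{V/T}(\theta^{\mathrm{half}}-\delta)$.

The integral weights allowed at the origin are $(0,0)$, $(1,0)$ and $(1,1)$. Let $\mathcal E\in\mathsf W$ be the sum of the three corresponding line bundles, and let $B=\mathrm{End}(\mathcal E)$, graded by polynomial degree.

Suppose that $\mathsf W$ is right admissible. For each of the three weights $w$, there is then an $E\in\mathsf W$ with $\mathrm{Hom}(\mathcal E,E)\simeq\mathrm{Hom}(\mathcal E,\mathcal O_0(w))$. The right-hand sides are the three graded simple $B$-modules.

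After localizing $V/\!/T$ at the origin, the minimal resolution of $E$ is finite and involves only summands of $\mathcal E$. So the simple modules have finite projective dimension, and their minimal graded resolutions are finite. The $3\times3$ matrix of Hilbert series of $B$ therefore has a polynomial inverse.

Counting monomials shows that every row of this matrix has sum

$$\sum_{n\geq0}\bigl((n+1)^3+(n+1)^2(n+2)\,t+(n+1)(n+2)^2t^2\bigr)t^{3n}=\frac{1+t^2}{(1-t)^2(1-t^3)^2}.$$

The reciprocal of this series is a row sum of the inverse matrix, yet it is not a polynomial. So $\mathsf W$ is not right admissible, and cannot be the rightmost term of any semiorthogonal decomposition.

### 5.2 The remaining hypotheses

All three stacks below are symmetric.

**5.2.1. Example. Good moduli spaces and quasi-smoothness.** Consider

$$\mathcal X_1=*/(\mathbb G_a^2\rtimes\mathbb G_m),\qquad\mathcal X_2=\operatorname{Spec}\mathbb C[u,v]\,/\,\mathbb G_m .$$

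In both cases $\mathbb G_m$ acts with weights $1$ and $-1$, and $u,v$ have cohomological degree $-2$. Both stacks have component lattice $\mathbb Z$, and hence a quadratic norm. The first is smooth but has no good moduli space. The second has a good moduli space but is not quasi-smooth.

By the Chevalley–Eilenberg and Koszul complexes respectively, $\mathrm{Hom}(E,F)$ is computed by

$$\bigl(\textstyle\bigwedge[\xi,\eta]\otimes E^\vee\otimes F\bigr)^{\mathbb G_m},$$

where $\xi,\eta$ have weights $\pm1$, and have degree $1$ for $\mathcal X_1$ and degree $3$ for $\mathcal X_2$. As $\xi\eta$ has weight zero, the two categories are Calabi–Yau, of dimensions $2$ and $6$. Every semiorthogonal decomposition of them is therefore orthogonal.

Each category is generated by the indecomposable objects $\mathbb C(w)$, and $\mathrm{Hom}(\mathbb C(w),\mathbb C(w+1))\neq0$. So neither has a non-trivial semiorthogonal decomposition.

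**5.2.2. Example. Norms.** Let $C$ be a nodal cubic, and $\widetilde C\to C$ its étale $\mathbb Z$-cover by an infinite chain of lines. Let $\mathcal T$ be a torus of rank two over $C$, split by $\widetilde C$, with monodromy of infinite order. The stack $\mathcal X=C/\mathcal T$ satisfies every assumption of §2.1.1 except the existence of a norm.

The category $\mathsf{Coh}(\mathcal X)$ consists of the coherent complexes with quasi-compact support on the étale $C$-scheme of characters of $\mathcal T$. One component of this scheme is $\widetilde C$.

In a $\mathsf{Perf}(C)$-linear semiorthogonal decomposition, two objects of different terms have vanishing sheaf $\mathcal Hom$ in one direction, and hence disjoint supports. So an object with connected support lies in a single term. The structure sheaves of all finite connected subchains of $\widetilde C$ must then lie in the same term.

This term has infinitely many weights at each point of $\mathcal X$. Thus $\mathsf{Coh}(\mathcal X)$ has no $\mathsf{Perf}(C)$-linear decomposition into terms of bounded weights, such as Theorem 3.1.1 provides.
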